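\documentclass{amsart}
\usepackage{amssymb}
\def\C{{\mathbf C}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\P{{\mathbf P}}
\def\A{{\mathbf A}}
\def\X{{\mathcal X}}
\def\E{{\mathcal E}}
\def\D{{\mathcal D}}
\def\OO{{\mathcal O}}
\def\VV{{\mathcal V}}
\def\Cur{\mathrm{Cur}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sect}[thm]{}

\title[The Shafarevich problem for Jacobians]
{The Shafarevich problem for Jacobians over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $S$ be a smooth complex curve and $g\ge 3$. We prove that only finitely
many non-isotrivial curves of genus $g$ over $\C(S)$ have a Jacobian with
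good reduction on $S$, apart from one explicit family of hyperelliptic curves
of even genus. No condition is imposed on the reduction of the curves
themselves. As a consequence, the isogeny class of a non-isotrivial abelian
variety of dimension at least $3$ over $\C(S)$, which may be infinite,
contains only finitely many Jacobians.

2020 Mathematics Subject Classification 14H10 (primary), 14H40, 14K02, 14D07
(secondary)
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a smooth irreducible algebraic curve over $\C$, let $K=\C(S)$, and
let $\bar K$ be an algebraic closure of $K$. Fix $g\ge2$. We write
$\Cur_g(S)$ for the set of $K$-isomorphism classes of non-isotrivial curves
$C$ of genus $g$ over $K$ whose Jacobian $J(C)$ has good reduction at every
point of $S$.

Over a number field the analogous set is finite, by Faltings' theorem on
abelian varieties \cite{F2} and Torelli's theorem. Over $K$ the two classical
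finiteness problems have different answers. Parshin and Arakelov
\cite{Parshin,Arakelov} proved that only finitely many non-isotrivial
\emph{curves} of genus $g$ have good reduction on $S$. For principally
polarized \emph{abelian varieties} this is false, even in the absence of
isotrivial factors: Faltings \cite{F1} found non-rigid families, which were
classified by Saito \cite{Saito}. Zarhin \cite{Zarhin} determined when a
single isogeny class is infinite. He showed that this happens for the Jacobian
$J$ of $y^5=x(x-1)(x-\lambda)$ over a finite extension of $\C(\lambda)$, and
that the class of $J^2$ then contains infinitely many principally polarized
members.

The set $\Cur_g(S)$ lies between these two problems. Arakelov's theorem does
not apply to it, because $C$ may degenerate to a curve of compact type at
points of $S$, and these points may move when $C$ is deformed. Our main result
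(Theorem \ref{main}) settles the question in every genus. For $g\ge3$ it reads
as follows.

\smallskip
{\sl If $g$ is odd, then $\Cur_g(S)$ is finite. If $g$ is even, then all but
finitely many members of $\Cur_g(S)$ are given over $\bar K$ by equations
\begin{equation}\label{exc}
y^2=(x-a)P(x),\qquad z^2=(x-b)P(x),
\end{equation}
where $P\in\C[x]$ is separable of degree $g+1$, $b\in\C$, $P(b)\ne0$ and
$a\in\bar K\setminus\C$.}
\smallskip

The curves \eqref{exc} are hyperelliptic, and they do make $\Cur_g(S)$
infinite for suitable $S$ (Example \ref{example}). For $g=2$ the exceptions
are the covers of constant elliptic curves, which are well known (see
\cite[Example 7.1]{VZ}). In every genus, then, Faltings' finiteness statement
holds for Jacobians without isotrivial factors. We also deduce that every
non-isotrivial isogeny class of dimension $g\ge3$ contains only finitely many
Jacobians (Corollary \ref{isog}).

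The theorem comes from a rigidity statement for families of curves of compact
type over a product of two curves (Theorem \ref{rigid}). The closest earlier
work known to us concerns locally symmetric families of Jacobians. In the
theorems of Hain and de Jong--Zhang \cite{Hain,JZ} (see also \cite{Moonen}), a
divisor of reducible curves is one of the cases left open; here it is the
whole difficulty. Lu and Zuo \cite{LZ1} brought Moriwaki's inequality to bear
on Shimura curves in the Torelli locus. We combine that inequality with
Bogomolov's instability theorem, in the manner of Reider \cite{Reider}, to
obtain a foliation, and then study its polar divisor. The last step, Lemma
\ref{CdF}, is a Castelnuovo--de Franchis argument taken in substance from
\cite{GST,GT} and \cite[Appendix]{LZ2}.

Section \ref{prelim} fixes terminology and lists the results on fibered
surfaces that we use. Section \ref{monod} treats monodromy over a product of
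curves. The main results are stated in Section \ref{results}. Theorem
\ref{rigid} is proved in Sections \ref{unstable}--\ref{constant}, and Theorem
\ref{main} in Section \ref{finite}.

\section{Curves and Jacobians}\label{prelim}

Curves over $K$ are smooth, projective and geometrically connected. A curve
over $\bar K$ is \emph{constant} if it comes from $\C$ by extension of
scalars, and a curve over $K$ is \emph{isotrivial} if it becomes constant over
$\bar K$. A stable curve is of \emph{compact type} if all its nodes are
separating.

\begin{defn}
A non-isotrivial curve $C$ over $K$ is \emph{exceptional} if one of the
following holds over $\bar K$:
\begin{itemize}
\item[(i)] $g=2$ and $C$ maps onto a constant elliptic curve;
\item[(ii)] $g\ge4$ is even, $C$ is hyperelliptic, and $C$ is a double cover
of a constant curve of genus $g/2$.
\end{itemize}
\end{defn}

\begin{ex}\label{example}
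The smooth model of \eqref{exc} is a $(\Z/2)^2$-cover of the $x$-line. Its
intermediate quotients are two curves of genus $g/2$ and a conic. Hence it is
hyperelliptic of genus $g$ and exceptional, and its Jacobian is isogenous to
the product of the Jacobians of the two quotients. Take
$S=\A^1\setminus\{P=0\}$ with coordinate $a$. Then the Jacobian has good
reduction on $S$ for every $b$. The stable model of the curve has exactly one
singular fiber over $S$, at $a=b$, where two curves of genus $g/2$ meet in a
point. So $\Cur_g(S)$ is infinite.

Conversely, let $C$ be exceptional with $g\ge4$. Let $\sigma$ be the covering
involution and $\iota$ the hyperelliptic one. They have $2$ and $2g+2$ fixed
points respectively. Therefore $C\to C/\langle\sigma,\iota\rangle=\P^1$ has
$g+1$ branch points with inertia $\iota$, one point $a$ with inertia $\sigma$
and one point $b$ with inertia $\sigma\iota$. Since $C/\sigma$ is constant of
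genus at least $2$, all of these but $a$ are constant in a suitable
coordinate. Thus $C$ has the form \eqref{exc}.
\end{ex}

\begin{rem}\label{twist}
As $\pi_1(S)$ is finitely generated, there is a finite \'etale Galois cover
$S'\to S$, with function field $K'$, such that $J(C)[3]$ is $K'$-rational for
all $C\in\Cur_g(S)$. Each such $C$ has stable reduction everywhere over $K'$
\cite{DM}, of compact type over $S'$. Since $\mathrm{Aut}(C)$ acts faithfully
on $J(C)[3]$, all $\bar K$-isomorphisms between such curves are defined over
$K'$. The sets $H^1(\mathrm{Gal}(K'/K),\mathrm{Aut}(C))$ are finite. Hence a
$\bar K$-isomorphism class contains only finitely many members of $\Cur_g(S)$.
\end{rem}

\begin{sect}\label{facts}{\bf Fibered surfaces}.
Let $f:X\to B$ be a non-isotrivial, relatively minimal, semistable fibration
of genus $g$, with $X$ and $B$ smooth and projective. Put $n=2g-2$,
$\omega=\omega_{X/B}$ and $\lambda=\deg f_*\omega>0$. Let $\delta_0$ be the
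number of non-separating nodes in the fibers. For $1\le i\le g/2$, let
$\delta_i$ be the number of nodes cutting off a subcurve of genus $i$. We have
$\omega^2=12\lambda-\sum_{i\ge0}\delta_i$. Moriwaki's inequality
\cite{Moriwaki} states that
$(8g+4)\lambda\ge g\delta_0+\sum_{i\ge1}4i(g-i)\delta_i$, that is,
\begin{equation}\label{mor}
\omega^2\ \ge\ \frac{g-1}{2g+1}\,\delta_0+\sum_{i\ge1}\beta(2i-1)\,\delta_i,
\qquad \beta(k):=\frac{3k(n-k)+2n}{n+3}.
\end{equation}
In particular $\omega^2>0$. If the generic fiber is not hyperelliptic, then
\begin{equation}\label{mor2}
\omega^2\ \ge\ \tfrac13\delta_0+3\delta_1+\tfrac{13}{3}\sum_{i\ge2}\delta_i .
\end{equation}
For $g\ge4$ this follows from \eqref{mor}. For $g=3$ it says that the
hyperelliptic divisor, whose class is $9\lambda-\delta_0-3\delta_1$ \cite{HM},
has non-negative degree on $B$.

We also use the following two theorems.
\begin{itemize}
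\item[(a)] (Fujita \cite{Fujita}.) Every subsheaf of
$R^1f_*\OO_X=(f_*\omega)^\vee$ has degree $\le0$.
\item[(b)] (Bogomolov \cite{Bogomolov}.) A rank two vector bundle on $X$ with
$c_1^2>4c_2$ has an invertible subsheaf $M$ such that $2M-c_1$ has positive
square and positive degree on ample classes. By the Hodge index theorem,
$2M-c_1$ then has positive degree on the fibers of $f$.
\end{itemize}
\end{sect}

\section{Monodromy over a product of curves}\label{monod}

\begin{defn}
Let $S$ and $T$ be smooth irreducible complex algebraic curves. A
\emph{product family} is a family of stable genus $g$ curves of compact type
over $S\times T$, with smooth generic fiber, whose moduli map is non-constant
on a general $S\times\{t\}$ and on a general $\{s\}\times T$.
\end{defn}

Fix a product family. The groups $H^1(C_{s,t},\C)$ of its fibers form a
polarized variation of Hodge structure $V$ on all of $S\times T$.

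\begin{lem}\label{split}
There is an orthogonal decomposition $V=V_S\oplus V_T$ into non-zero
subvariations defined over $\mathbf R$ such that the Hodge decomposition of
$V_S$ is flat along $T$, and that of $V_T$ is flat along $S$. In particular,
$\pi_1(T)$ acts unitarily on $V_S$ and $\pi_1(S)$ acts unitarily on $V_T$.
\end{lem}

\begin{proof}
The representation $V$ of $\pi_1(S)\times\pi_1(T)$ is semisimple \cite{D1}.
Its isotypic components have the form $(A\boxtimes A')\otimes M$, with $A$ and
$A'$ irreducible local systems on $S$ and $T$. By \cite[Prop. 1.13]{D2}, each
irreducible constituent of a polarizable complex variation underlies such a
variation, unique up to a shift of the bigrading, and the multiplicity spaces
carry Hodge structures that make the isotypic decomposition an isomorphism of
variations. We apply this on $S$, on $T$ and on $S\times T$. Since $V$ has
only two Hodge types, at most one of $A$, $A'$ has more than one type.

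Let $V_S$ be the sum of the components in which $A$ has two types,
equivalently, in which $A$ is not unitary. Let $V_T$ be the sum of the others.
This condition is preserved by conjugation and by duality, so the
decomposition is real and orthogonal. The flatness assertions are clear. Both
summands are non-zero by Torelli's theorem.
\end{proof}

An irreducible curve $\Delta\subset S\times T$ over which the fibers are
singular is called \emph{moving} if it dominates both $S$ and $T$.

\begin{lem}\label{moving}
Let $C$ be the fiber at a general point of a moving curve $\Delta$.
\begin{itemize}
\item[(i)] Near each node of $C$ the family has an equation $xy=q$, where $q$
is a reduced equation of $\Delta$. All components of $C$ have positive genus.
\item[(ii)] If some node of $C$ cuts off a curve of genus one, then
$V|_{S\times\{t\}}$ has infinite local monodromy at some puncture of $S$.
\end{itemize}
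\end{lem}

\begin{proof}
Work on a small bidisc in which $\Delta$ is the graph of a biholomorphism
$s=s(t)$, and trivialize $V$ there. Let $\Pi(s,t)$ be the projector onto
$V^{1,0}$ along $V^{0,1}$. By Lemma \ref{split}, $\Pi=\Pi_S(s)+\Pi_T(t)$. The
derivatives of the period map are $\theta_S=\partial_s\Pi$ and
$\theta_T=\partial_t\Pi$; they take values in $V_S$ and $V_T$ respectively.

A node $e$ divides $C$ into subcurves $Y$ and $Y'$. Let $\epsilon$ be the flat
projector onto $H^1(Y)$ along $H^1(Y')$. On $\Delta$ we have
\begin{equation}\label{comm}
[\epsilon,\Pi_S(s)]+[\epsilon,\Pi_T(t)]=0 .
\end{equation}
We claim that $[\epsilon,\theta_T]$ is not identically zero. If it were, then
complex conjugation would give $[\epsilon,\partial_{\bar t}\Pi]=0$ as well, so
$[\epsilon,\Pi_T]$ would be constant. By \eqref{comm}, $[\epsilon,\Pi_S]$
would be the opposite constant. Then $\epsilon$ would commute with $\Pi$ on
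the whole bidisc. This is impossible, because the polarized Jacobian of a
smooth curve is indecomposable.

Let $\Omega$ be the block of the period matrix that pairs $Y$ with $Y'$. The
claim says that $\partial_t\Omega\ne0$ at a general point of $\Delta$. On the
versal deformation of $C$, let $xy=q$ be the equation at $e$. Then
$\Omega=q\Phi$, and along $q=0$ the matrix $\Phi$ is a constant multiple of
$(\eta_i(e)\eta'_j(e))$, where $\eta_i$ and $\eta'_j$ are the normalized
differentials of the two sides. For a curve with one node this is the formula
of Fay and Yamada (\cite[Ch. III]{Fay}, \cite{Yamada}), and the general case
follows by continuity. Hence $\partial_tq\ne0$ and $\Phi\ne0$ at our point. On
a curve of compact type, regular differentials vanish on all rational
components. So neither component through $e$ is rational. This proves (i).

Now let $Y$ have genus one, and let $u$ span $H^{1,0}(Y)$. By the claim and
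the symmetry of the period matrix, $(1-\epsilon)\theta_Tu\ne0$.
Differentiating \eqref{comm} gives $\theta_Su\ne0$ too. Thus $u\notin V_T$ and
$s'(t)\theta_Su+\theta_Tu\ne0$, so the elliptic curve $Y$ varies along
$\Delta$. On a finite cover of an open part of $\Delta$, the local system
$H^1(Y)$ is therefore irreducible, and its projection to $V_S$ is injective.
Its local monodromy at a pole of the $j$-invariant is not semisimple. This
monodromy is a commuting product $\gamma\gamma'$, where $\gamma'\in\pi_1(T)$
and $\gamma$ is either trivial or a power of a loop around a puncture of $S$.
Since $\gamma'$ is semisimple on $V_S$, the element $\gamma$ acts with
infinite order.
\end{proof}

\section{Main results}\label{results}

\begin{thm}\label{main}
For every $S$ and every $g\ge2$, the set $\Cur_g(S)$ contains only finitely
many non-exceptional curves.
\end{thm}

We deduce this from the following statement.

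\begin{thm}\label{rigid}
In a product family, the generic fiber over $S\times\{t\}$ is exceptional for
general $t\in T$. In particular, there are no product families of odd genus,
and none with non-hyperelliptic generic fiber.
\end{thm}

An exceptional curve is hyperelliptic of even genus, and its Jacobian has an
isotrivial factor. So Theorem \ref{main} has the following consequence.

\begin{cor}\label{traceless}
The set $\Cur_g(S)$ is finite if $g$ is odd. For every $g$, it contains only
finitely many non-hyperelliptic curves, and only finitely many curves whose
Jacobian has zero $\bar K/\C$-trace.
\end{cor}

\begin{cor}\label{isog}
Let $A$ be a non-isotrivial abelian variety of dimension $g\ge3$ over $K$. Up
to $K$-isomorphism, there are only finitely many curves $C$ over $K$ such that
$J(C)$ is $K$-isogenous to $A$.
\end{cor}

\begin{proof}
Shrink $S$ so that $A$ has good reduction on it. Then all these curves lie in
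$\Cur_g(S)$. By Theorem \ref{main} and Remark \ref{twist}, it is enough to
show that the exceptional ones fall into finitely many $\bar K$-isomorphism
classes. So let $g\ge4$ be even, and write $C$ in the form \eqref{exc}.

For fixed $P$, the family $y^2=(x-c)P(x)$ with parameter $c$ has Zariski dense
monodromy in $\mathrm{Sp}_g$ \cite[10.1.16]{KS}. Hence the Jacobian of the
quotient $y^2=(x-a)P(x)$ of $C$ has zero trace. This quotient is defined over
$K'$ and belongs to $\Cur_{g/2}(S')$. By Corollary \ref{traceless}, there are
finitely many possibilities for it. Therefore there are finitely many for $a$
and the set of roots of $P$, up to $\mathrm{PGL}_2(\C)$.

Fix $P$ and $a$. Then $C$ is determined over $\bar K$ by $b\in\P^1(\C)$. The
Jacobian of $z^2=(x-b)P(x)$ is isogenous to the $\bar K/\C$-trace of $A$. As
$b$ varies, these Jacobians describe a curve in $\mathcal A_{g/2}$. It is not
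weakly special, because its monodromy is Zariski dense and
$\dim\mathcal A_{g/2}>1$. By a theorem of Orr \cite{Orr}, an irreducible curve
that is not weakly special meets each isogeny class in a finite set. So only
finitely many $b$ occur.
\end{proof}

\begin{rem}
Corollary \ref{isog} fails for $g=2$: in Example \ref{example}, let $b$ run
through the values for which $z^2=(x-b)P(x)$ lies in a given isogeny class.
Note also that our results concern Jacobians of curves over $K$. We make no
assertion about abelian varieties that become Jacobians only after a quadratic
twist.
\end{rem}

\section{The Kodaira--Spencer extension}\label{unstable}

In this section and the next we fix a product family whose generic fiber is
\emph{not hyperelliptic}. In particular $g\ge3$.

\begin{sect}\label{model}{\bf A semistable model}.
The statements to be proved concern the general fiber, so we may pass to
finite \'etale covers of $S$ and $T$ and shrink $T$. We may thus assume that
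the $3$-torsion of the Jacobian is constant, and that the family extends to a
stable family over $B\times T$, where $B$ is the smooth completion of $S$.
Shrink $T$ further so that the following hold. The curve $T$ has an \'etale
coordinate $t$. The discriminant is a disjoint union of curves $\{s\}\times T$
and of moving curves contained in $S\times T$. The moving curves are \'etale
over $B$ and $T$, and Lemma \ref{moving} holds at all their points. Over the
curves $\{s\}\times T$ the total space has only locally trivial families of
singularities $xy=s^m$.

Resolving these singularities minimally gives a semistable family
$\X\to B\times T$ with $\X$ smooth over $T$. We call its singular fibers
\emph{moving} if they lie over a moving curve, and \emph{fixed} otherwise. At
a node of a fixed fiber there are coordinates $(x,y,t)$ with $s=xy$. At a node
of a moving fiber there are coordinates $(x,y,s)$ with
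\begin{equation}\label{node}
t=t_0(s)+xy .
\end{equation}

Let $\E$ be the rank two bundle that equals $\Omega^1_{\X/B}$ away from the
nodes of the fixed fibers, and has the basis $dx/x,\ dt$ at those nodes. Let
$Z$ be the curve of nodes of the moving fibers. By \eqref{node}, there is an
exact sequence
\begin{equation}\label{ks}
0\to\OO_\X\xrightarrow{\ dt\ }\E\to I_Z\otimes\omega_{\X/B\times T}\to0 .
\end{equation}
On a smooth fiber, its extension class is the Kodaira--Spencer class of
$\partial/\partial t$. On a general fiber this class is non-zero.

For general $t\in T$, let $f:X\to B$ be the restriction of $\X$ to
$B\times\{t\}$; we use the notation of \ref{facts}. Let $N$ be the number of
nodes in the moving fibers of $X$. Then $c_1(\E|_X)=\omega$ and
$c_2(\E|_X)=N$.
\end{sect}

\begin{prop}\label{unst}
The restriction of $\E$ to the generic fiber of $\X\to B\times T$ is not
semistable.
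\end{prop}

\begin{proof}
Let $E_1,\dots,E_r$ be the subcurves of genus one cut off by the nodes of the
moving fibers of $X$. They are smooth by Lemma \ref{moving}(i), and disjoint
because $g\ge3$. We have $E_i^2=-1$ and $\omega E_i=1$. Restriction of forms
gives a surjection $\E|_X\to\bigoplus\Omega^1_{E_i}$. Since
$\deg\Omega^1_{E_i}=0$, its kernel $\E'$ is a vector bundle with
$c_1=\omega-\sum E_i$ and $c_2=N-r$. Hence
\[
c_1(\E')^2-4c_2(\E')=\omega^2-3r-4(N-r).
\]
This number is positive. If $N=0$, it equals $\omega^2$. If $N>r$, use
\eqref{mor2}. If $r>0$, then $\delta_0>0$ by Lemma \ref{moving}(ii), and we
use \eqref{mor2} again.

By \ref{facts}(b), $\E'$ is not semistable on the general fiber of $f$, where
it coincides with $\E$. Since $t$ is general and semistability is an open
condition, the proposition follows.
\end{proof}

\begin{sect}\label{field}{\bf The vector field}.
On the generic fiber, $\E$ has a line subbundle $M$ of degree greater than
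$g-1$. It maps non-trivially to the canonical bundle. Let $v$ be the rational
section of $\E^\vee\subset T_\X$ that kills $M$ and satisfies $v(t)=1$. Note
that $v$ kills all functions on $B$. Let $\D$ be the polar divisor of $v$ as a
section of $\E^\vee$. Its degree on the fibers is $d=n-\deg M$. Since
\eqref{ks} does not split generically,
\[
0<d<g-1 .
\]
Let $h$ be the canonical section of $\OO(\D)$. Then $w=hv$ is a regular
section of $\E^\vee(\D)$ with $w(t)=h$, and its zero locus has codimension at
least two. Since $dt$ vanishes on $Z$ as a section of $\E$, so does $h$.

For general $t$, the divisor $D=\D|_X$ is effective and passes through all
nodes of the moving fibers, and $w$ has finitely many zeros on $X$. Thus
$c_2(\E^\vee(\D)|_X)\ge0$, that is,
\begin{equation}\label{reider}
\omega D-D^2\le N .
\end{equation}
\end{sect}

\section{The polar divisor}\label{polar}

We keep the notation of Section \ref{unstable}.

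\begin{lem}\label{nef}
The divisor $D$ is nef, and $D\Gamma\ge1$ for every component $\Gamma$ of a
moving fiber.
\end{lem}

\begin{proof}
Let $\Gamma$ be a component of the moving fiber over $s\in B$. If
$\Gamma\not\subset D$, then $D\Gamma\ge1$ because $D$ passes through a node on
$\Gamma$. Let $\Gamma\subset D$. The fiber $\X_s$ of $\X\to B$ is a smooth
surface near $\Gamma$, with tangent bundle $\E^\vee$. Since $w(t)=0$ on
$\Gamma$, the field $w$ restricts to a non-zero section of $T_\Gamma(D)$.
Suppose this section had no zeros. Then $\Gamma$ would be a compact leaf of a
foliation on $\X_s$ without singular points on $\Gamma$, and so would have
self-intersection zero in $\X_s$ \cite{CS}. But $\Gamma$ is a component of a
reducible fiber of $\X_s\to T$, so its self-intersection is negative. Hence
$D\Gamma\ge2g(\Gamma)-1$, which is positive by Lemma \ref{moving}(i).

Next let $\Gamma\subset D$ lie in any other fiber. By \eqref{ks}, $w|_\Gamma$
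is a non-zero section of $\omega^{-1}(D)|_\Gamma$. So
$D\Gamma\ge\omega\Gamma\ge0$.

Every remaining component $\Gamma$ of $D$ lies on a prime divisor
$\mathcal G\subset\D$ that dominates $B\times T$. Let $\mu$ be the
multiplicity of $\mathcal G$ in $\D$, and put $G=\mathcal G|_X$. At a general
point of $\mathcal G$, the vector $w$ is non-zero and tangent to the fiber of
$\X\to B\times T$, hence transverse to $\mathcal G$. Applying $w$ to local
equations of $\mathcal G$, we get a non-zero section of
$\OO(\D+\mathcal G)|_{\mathcal G}$. As $t$ is general, $(D+G)\Gamma\ge0$.
Also $D-\mu G$ is effective and does not contain $\Gamma$. Therefore
\[
(\mu+1)D\Gamma=\mu(D+G)\Gamma+(D-\mu G)\Gamma\ge0 .\qedhere
\]
\end{proof}

\begin{lem}\label{small}
We have $N>0$ and $d\le3$. If $d=3$, then $D^2\le N/26$.
\end{lem}

\begin{proof}
Put $\rho=d/n$, so that $0<\rho<1/2$. Each node $e$ of a moving fiber cuts
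that fiber into two subcurves. Let $Y_e$ be one of them for which the odd
number $k_e=\omega Y_e$ is at most $n/2$. We have $Y_e^2=-1$, and
$Y_eY_{e'}=0$ for $e\ne e'$. Put $j_e=(D-\rho\omega)Y_e$. By Lemma \ref{nef},
$j_e\ge1-\rho k_e$.

The class $D-\rho\omega+\sum j_eY_e$ has degree zero on the fibers. By the
Hodge index theorem its square is $\le0$, that is,
\[
D^2-2\rho\,\omega D+\rho^2\omega^2+\sum_e j_e^2\le0 .
\]
Together with \eqref{reider}, this gives
\[
(1-2\rho)D^2+\rho^2\omega^2+\sum_e j_e^2\le2\rho N .
\]
Since $D^2\ge0$ and $\omega^2>0$, we get $N>0$. By \eqref{mor},
\begin{equation}\label{key}
(1-2\rho)D^2+\sum_e c_e\le0,\qquad c_e:=\rho^2\beta(k_e)+j_e^2-2\rho .
\end{equation}

Assume that $d\ge3$, and note that $n\ge2d+2$. We estimate $c_e$, writing
$k=k_e$.

{\bf Case 1}: $dk\ge n$. Since $\beta$ is increasing on $[0,n/2]$,
\[
\rho\beta(k)\ge\rho\beta(n/d)=\frac{3n(1-1/d)+2d}{n+3}\ge2,
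\]
and the last inequality is strict if $d\ge4$. So $c_e\ge0$, and $c_e>0$ if
$d\ge4$.

{\bf Case 2}: $dk<n$. Then $j_e^2\ge(1-\rho k)^2$, and
\begin{align*}
c_e&\ge\bigl(1-\rho(k+1)\bigr)^2+\rho^2\bigl(\beta(k)-2k-1\bigr)\\
&=\bigl(1-\rho(k+1)\bigr)^2+\rho^2\,\frac{(k+1)(n-3k-3)}{n+3}.
\end{align*}
If $d\ge4$, then $n\ge\max(4k+2,10)>3k+3$, so $c_e>0$. If $d=3$, then $n-3k$
is positive and odd, so $c_e\ge0$ unless $n=3k+1$. In that case $n\ge10$, and
the bound reads $c_e\ge-2/(n(n+3))$.

Thus $d\ge4$ contradicts \eqref{key}. For $d=3$, either $D^2=0$, or $n\ge10$
and
\[
D^2\le\frac{2N}{(n-6)(n+3)}\le\frac N{26}.\qedhere
\]
\end{proof}

\begin{prop}\label{h0}
On a general fiber $C$ of $\X\to B\times T$ we have $h^0(C,\OO(\D))=1$.
\end{prop}

\begin{proof}
Suppose not. Since $C$ is not hyperelliptic, Lemma \ref{small} shows that
$d=3$ and that $\D|_C$ spans a complete pencil without base points. So
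$\VV=f_*\OO_X(D)$ has rank two. We compute its degree in two ways. Write $F_s$
for the fiber of $f$ over $s$.

{\bf Step 1}. Let $\tau_s$ be the length at $s$ of the torsion of
$R^1f_*\OO(D)$. By base change, $\tau_s\ge h^0(F_s,\OO(D))-2$. The map
$R^1f_*\OO\to R^1f_*\OO(D)$ is generically surjective. Hence, by
\ref{facts}(a), the quotient of $R^1f_*\OO(D)$ by its torsion has degree at
least $-\lambda$. The Riemann--Roch formula
\[
\deg\VV-\deg R^1f_*\OO(D)=\lambda+\tfrac12(D^2-\omega D)
\]
and \eqref{reider} now give $\deg\VV-\sum\tau_s\ge-N/2$.

{\bf Step 2}. Evaluation defines a section $\mathrm{ev}$ of $f^*\VV^\vee(D)$,
whose zeros lie in finitely many fibers. Let $G=\sum G_s$ be the divisorial
part of its zero scheme, with $G_s$ supported on $F_s$. Let $l_s$ be the
length along $F_s$ of the residual finite zero scheme. Then
$\sum l_s=c_2(f^*\VV^\vee(D-G))=(D-G)^2-3\deg\VV$. Therefore
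\[
D^2-3\deg\VV=\sum_s z_s,\qquad z_s:=l_s+2DG_s-G_s^2\ge0 .
\]
By Lemma \ref{nef}, $z_s\ge1$ if $F_s$ is moving and $\mathrm{ev}$ has a zero
on it. Combining this formula with Step 1, we obtain
\begin{equation}\label{count}
\sum_s(z_s+3\tau_s)\le D^2+\tfrac32N .
\end{equation}

{\bf Step 3}. By Lemma \ref{nef}, a moving fiber $F_s$ has at most three
components, so it has $\nu\le2$ nodes. We claim that $z_s+3\tau_s\ge2\nu$ if
no component of $F_s$ lies in $D$.

Since $h$ vanishes at the nodes, its restriction to any one component extends
by zero to a section of $\OO(D)$ on $F_s$. We get $\nu+1$ independent
sections. If they do not span $H^0(F_s,\OO(D))$, then $\tau_s\ge\nu$ and the
claim holds. Suppose that they span. If $\nu=2$, then $\tau_s\ge1$, and
$z_s\ge1$ because $\mathrm{ev}$ vanishes at the nodes. If $\nu=1$, then the
two sections form a basis of the fiber of $\VV$ at $s$. Their common zero
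scheme on $F_s$ is finite of length $d-1=2$, so $z_s\ge2$. This proves the
claim.

By Lemma \ref{nef}, at most $D^2$ moving fibers contain a component of $D$.
Together they have at most $2D^2$ nodes. So \eqref{count} gives
$2(N-2D^2)\le D^2+\frac32N$, that is, $N\le10D^2$. This contradicts Lemma
\ref{small}.
\end{proof}

\section{Constant quotients}\label{constant}

\begin{lem}\label{CdF}
Let $Y\to U$ be a non-isotrivial smooth family of compact Riemann surfaces of
genus $g\ge3$ over a disc with coordinate $s$. Let $W$ be a space of flat
classes in $H^1(Y_s,\C)$ that have type $(1,0)$ for all $s$, and suppose that
$\dim W\ge g/2$. Assume one of the following:
\begin{itemize}
\item[(a)] the fibers are hyperelliptic;
\item[(b)] $\partial/\partial s$ lifts to a meromorphic vector field $v$ whose
polar divisor cuts out on each fiber a divisor with $h^0=1$.
\end{itemize}
Then $\dim W=g/2$, and there is a curve $C'$ of genus $g/2$ such that every
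$Y_s$ is a double cover of $C'$, with $W$ the pullback of $H^0(C',\Omega^1)$.
\end{lem}

\begin{proof}
Let $\eta_1,\dots,\eta_m$ be a basis of $W$; note that $m\ge2$. Integrating
along the fibers from a section gives holomorphic functions $F_i$ on the
universal cover of $Y$. Their periods are constant, so the $dF_i$ are
holomorphic forms on $Y$.

We first arrange that $dF_i\wedge dF_j=0$. In case (a), integrate from a
Weierstrass section. Then $dF_i\wedge dF_j$ is invariant under the
hyperelliptic involution, and an invariant holomorphic $2$-form on $Y$ is
zero. In case (b), the meromorphic function $v(F_i)$ is constant on the
fibers. After subtracting a function of $s$ from $F_i$, we have $v(F_i)=0$,
and the $dF_i$ are again proportional.

Near a point where $\eta_1\ne0$, take $s$ and $u=F_1$ as coordinates. There
$F_i=\varphi_i(u)$. The function $\varphi_i'(u)=dF_i/dF_1$ is meromorphic on
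$Y$, and by induction so are all higher derivatives of $\varphi_i$. Let $L$ be
the field generated over $\C$ by these derivatives. It contains the
non-constant function $\varphi_2'$, and it embeds in the function field of a
fiber. Hence $L$ is the function field of a smooth projective curve $C'$, and
we obtain a meromorphic map $p:Y\dashrightarrow C'$. Each
$dF_i=\varphi_i'\,d\varphi_2'/\varphi_2''$ is the pullback of a rational
differential on $C'$, which must be regular. So $C'$ has genus $g'\ge m\ge2$,
and $p$ is holomorphic.

The maps $Y_s\to C'$ have a common degree $l$. They are ramified, since
otherwise the family would be isotrivial. So $l\ge2$, and Hurwitz's formula
gives
\[
2g-4\ge l(2g'-2)\ge l(g-2).
\]
It follows that $l=2$ and $g'=m=g/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
First let $g=2$. Then $V_S$ and $V_T$ have rank two. The Hodge decomposition
of $V_T$ varies along $T$, so $\pi_1(T)$ acts irreducibly on $V_T$. Hence
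$\pi_1(S)$ acts on $V_T$ by a real unitary character, that is, by $\pm1$. By
the theorem of the fixed part \cite{D1}, the Jacobian over $S\times\{t\}$ has
an isotrivial elliptic factor. So the curve is exceptional.

Now let $g\ge3$, and let $C$ be the fiber at a general point $(s,t)$. Consider
small discs through this point in $S\times\{t\}$ and in $\{s\}\times T$. If
$C$ is hyperelliptic, condition (a) of Lemma \ref{CdF} holds on both discs.
Otherwise condition (b) holds on both, by Proposition \ref{h0} applied to the
family and to the family with $S$ and $T$ interchanged.

We have the orthogonal decomposition
$H^0(C,\Omega^1)=V_S^{1,0}\oplus V_T^{1,0}$. The first summand is flat along
$T$ and the second along $S$. One of them has dimension at least $g/2$, and by
Lemma \ref{CdF} its dimension is exactly $g/2$. Then the other has dimension
$g/2$ as well, and the lemma applies to it too. We obtain two involutions of
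$C$, acting on the two summands by $(1,-1)$ and by $(-1,1)$. Their product
acts by $-1$, so $C$ is hyperelliptic. Moreover, all fibers over the disc in
$S\times\{t\}$ are double covers of one curve $C'$ of genus $g/2$. Being a
double cover of $C'$ is a constructible condition, so it holds for the
geometric generic fiber over $S\times\{t\}$.
\end{proof}

\section{Finiteness}\label{finite}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S'$ be as in Remark \ref{twist}, and let $B'$ be its smooth completion.
Every $C\in\Cur_g(S)$ defines a morphism from $B'$ to the stack
$\overline{\mathcal M}_g$. The Arakelov inequality for abelian schemes
\cite{F1,D2} gives
\[
\lambda\le\tfrac g2\bigl(2g(B')-2+\#(B'\setminus S')\bigr).
\]
The class $12\lambda-\sum\delta_i$ is ample on the coarse moduli space
\cite{HM}, and its degree on $B'$ is at most $12\lambda$. Morphisms
$B'\to\overline{\mathcal M}_g$ of bounded degree form a stack of finite type
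\cite{Olsson}. So there are a $\C$-scheme $H$ of finite type and a family of
stable curves over $B'\times H$ in which all our morphisms occur.

Let $H^0\subset H$ be the set of points at which the family over $B'$ is of
compact type over $S'$ and has smooth, non-isotrivial, non-exceptional generic
fiber. This set is constructible. Only the last condition needs comment. For
$g\ge4$, being exceptional means that the moduli map lands in one of the
curves obtained from \eqref{exc} by varying $a$, and these form an algebraic
family with parameters $(P,b)$. For $g=2$, the condition depends only on the
monodromy representation of $\pi_1(S')$, which is locally constant.

Write $H^0$ as a finite union of irreducible locally closed subsets. Any two
points of one subset lie in the image of a morphism from a smooth irreducible
curve $T$ to that subset. By Theorem \ref{rigid}, the induced family over
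$S'\times T$ is not a product family. Its moduli map is non-constant along
$S'$, so it is constant along $T$. Thus all points of one subset define the
same curve over $\bar K$, and the non-exceptional members of $\Cur_g(S)$ fall
into finitely many $\bar K$-isomorphism classes. Remark \ref{twist} completes
the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arakelov} S. Ju. Arakelov, Families of algebraic curves with fixed
degeneracies, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971) 1269--1293.

\bibitem{Bogomolov} F. A. Bogomolov, Holomorphic tensors and vector bundles on
projective varieties, Math. USSR Izv. 13 (1979) 499--555.

\bibitem{CS} C. Camacho, P. Sad, Invariant varieties through singularities of
holomorphic vector fields, Ann. of Math. 115 (1982) 579--595.

\bibitem{D1} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IHES 40 (1971)
5--58.

\bibitem{D2} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in:
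Discrete groups in geometry and analysis, Progr. Math. 67 (Birkh\"auser, 1987),
pp. 1--19.

\bibitem{DM} P. Deligne, D. Mumford, The irreducibility of the space of curves
of given genus, Publ. Math. IHES 36 (1969) 75--109.

\bibitem{F1} G. Faltings, Arakelov's theorem for abelian varieties, Invent.
Math. 73 (1983) 337--347.

\bibitem{F2} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten
\"uber Zahlk\"orpern, Invent. Math. 73 (1983) 349--366.

\bibitem{Fay} J. Fay, Theta functions on Riemann surfaces, Lecture Notes in
Math. 352 (Springer, 1973).

\bibitem{Fujita} T. Fujita, On K\"ahler fiber spaces over curves, J. Math.
Soc. Japan 30 (1978) 779--794.

\bibitem{GST} V. Gonz\'alez-Alonso, L. Stoppino, S. Torelli, On the rank of
the flat unitary summand of the Hodge bundle, arXiv:1709.05670.

\bibitem{GT} V. Gonz\'alez-Alonso, S. Torelli, Families of curves with Higgs
field of arbitrarily large kernel, arXiv:1812.05891.

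\bibitem{Hain} R. Hain, Locally symmetric families of curves and Jacobians,
in: Moduli of curves and abelian varieties (Vieweg, 1999), pp. 91--108.

\bibitem{HM} J. Harris, I. Morrison, Moduli of curves (Springer, 1998).

\bibitem{JZ} A. J. de Jong, S.-W. Zhang, Generic abelian varieties with real
multiplication are not Jacobians, in: Diophantine geometry (Ed. Norm., Pisa,
2007), pp. 165--172.

\bibitem{KS} N. Katz, P. Sarnak, Random matrices, Frobenius eigenvalues, and
monodromy (Amer. Math. Soc., 1999).

\bibitem{LZ1} X. Lu, K. Zuo, The Oort conjecture on Shimura curves in the
Torelli locus of curves, arXiv:1405.4751.

\bibitem{LZ2} X. Lu, K. Zuo, On the slope of hyperelliptic fibrations with
positive relative irregularity, arXiv:1311.7271.

\bibitem{Moonen} B. Moonen, The Coleman--Oort conjecture: reduction to three
key cases, arXiv:2201.11971.

\bibitem{Moriwaki} A. Moriwaki, Relative Bogomolov's inequality and the cone
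of positive divisors on the moduli space of stable curves, J. Amer. Math. Soc.
11 (1998) 569--600.

\bibitem{Olsson} M. Olsson, A boundedness theorem for Hom-stacks, Math. Res.
Lett. 14 (2007) 1009--1021.

\bibitem{Orr} M. Orr, Families of abelian varieties with many isogenous
fibres, J. reine angew. Math. 705 (2015) 211--231.

\bibitem{Parshin} A. N. Parshin, Algebraic curves over function fields I, Izv.
Akad. Nauk SSSR Ser. Mat. 32 (1968) 1191--1219.

\bibitem{Reider} I. Reider, Vector bundles of rank 2 and linear systems on
algebraic surfaces, Ann. of Math. 127 (1988) 309--316.

\bibitem{Saito} M.-H. Saito, Classification of nonrigid families of abelian
varieties, T\^ohoku Math. J. 45 (1993) 159--189.

\bibitem{VZ} E. Viehweg, K. Zuo, A characterization of certain Shimura curves
in the moduli stack of abelian varieties, arXiv:math/0207228.

\bibitem{Yamada} A. Yamada, Precise variational formulas for abelian
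differentials, Kodai Math. J. 3 (1980) 114--143.

\bibitem{Zarhin} Yu. G. Zarhin, Isogeny classes of abelian varieties over
function fields, Proc. London Math. Soc. 96 (2008) 312--334.

\end{thebibliography}
\end{document}
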